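\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\red}{{\operatorname{red}}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Kalg}{K_{\operatorname{alg}}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\glie}{\mathfrak{g}}
\newcommand{\nlie}{\mathfrak{n}}
\newcommand{\qlie}{\mathfrak{q}}
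\newcommand{\tensor}{\otimes}

\newtheorem*{theorem}{Theorem}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\swapnumbers
\newtheorem{stmt}{}[subsection]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Centers of centralizers in any characteristic]{Centers of
  centralizers in any characteristic and Frobenius splitting of
  unipotent classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $G$ be a connected reductive group over a field $K$, with center
  $\zeta_G$, and let $y \in G(K)$. We prove that the center of the
  scheme-theoretic centralizer $C_G(y)$ is smooth modulo $\zeta_G$,
  with no hypothesis on the characteristic or on the isogeny type. For
  elements of $\Lie(G)$, the same statement holds for all elements
  exactly when the characteristic is good and does not divide the order
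  of the fundamental group of the derived group.

  The main tool is a theorem valid in every positive characteristic:
  each unipotent class of a simply connected semisimple group has a
  canonical Frobenius splitting, and so its ring of regular functions
  has a good filtration.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a field $K$ of
characteristic $p$. Write $\glie$ for its Lie algebra, $\zeta_G$ for its
center, $G'$ for its derived group, and $\pi_1(G')$ for the kernel of the
simply connected cover of $G'$. Centralizers and centers are always
taken in the sense of group schemes. For $y \in G(K)$ and $Y \in \glie$,
put
\[
  Z_y = Z(C_G(y)), \qquad Z_Y = Z(C_G(Y)).
\]

McNinch and Testerman \cite[Theorem A]{MT} used a Springer isomorphism to
prove that $Z_y$ and $Z_Y$ are smooth when $G$ is $D$-standard. For
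semisimple $G$, this means that $p$ is very good. Herpel
\cite[Theorem 1.1]{Herpel} then showed that all centralizers of subgroup
schemes of $G$ are smooth if and only if $p$ is zero or \emph{pretty
good}. The latter condition means that $p$ is good, that $p$ does not
divide the order of $\pi_1(G')$, and that $\zeta_G$ is smooth. Since $Z_y$
and $Z_Y$ are themselves centralizers, they are smooth in that range.

If $p$ is bad or divides the order of $\pi_1(G')$, there is no Springer
isomorphism, and $C_G(y)$ can fail to be smooth even for an adjoint group;
see \cite{Cotner26}. A regular unipotent element of $\PGL_2$ in
characteristic $2$ is an example. In bad characteristic, the closest
earlier result known to us is due to Cotner
\cite[Theorem 1.2 and Corollary 1.4]{Cotner22}, building on Steinberg's
work on regular elements: if $y$ is strongly regular and $p$ does not
divide the order of $\pi_1(G')$, then $C_G(y)$ is commutative and is smooth
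modulo $\zeta_G$.

Our first result shows that, for group elements, $\zeta_G$ is the only
obstacle to smoothness.

\begin{theoremalpha}
  \label{thm:group}
  Let $G$ be any connected reductive group over any field $K$, and let
  $y \in G(K)$.
  \begin{itemize}
  \item[(a)] $Z_y/\zeta_G$ is smooth over $K$.
  \item[(b)] More generally, $C_G(H)/\zeta_G$ is smooth for each closed
    subgroup scheme $H \subset C_G(y)$ with $H(\Kalg) = C_G(y)(\Kalg)$,
    where $\Kalg$ is an algebraic closure of $K$.
  \item[(c)] If $\zeta_G$ is smooth, then $Z_y$ is smooth. If $y$ is
    unipotent, the converse holds.
  \end{itemize}
\end{theoremalpha}

For instance, $Z_y$ is smooth for every element of every adjoint group,
including $E_8$ in characteristics $2$, $3$ and $5$.

Part (b) applies to the reduced centralizer $C = C_G(y)_\red$ over an
algebraically closed field. If $\zeta_G$ is smooth, it shows that $Z(C)$ is
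smooth with Lie algebra $\glie^C$; see \ref{stmt:reduced}. For unipotent
$y$, the center of $C$ was studied class by class by Lawther and
Testerman \cite{LT} in good characteristic, and by Simion
\cite{Simion1,Simion2} for the exceptional groups in bad characteristic.
Our proof does not use the classification of unipotent classes.

The Lie algebra behaves differently, and here the known range cannot be
enlarged.

\begin{theoremalpha}
  \label{thm:lie}
  Suppose that $K$ is algebraically closed and $p>0$. Let $X \in \glie$ be
  the regular nilpotent element given by a sum of non-zero root vectors,
  one for each simple root. The following are equivalent:
  \begin{itemize}
  \item[(i)] $p$ is good for $G$ and does not divide the order of
    $\pi_1(G')$.
  \item[(ii)] $Z_Y/\zeta_G$ is smooth for every $Y \in \glie$.
  \item[(iii)] $Z_X/\zeta_G$ is smooth.
  \item[(iv)] $X \in \Lie((Z_X)_\red)$.
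  \end{itemize}
  In particular, all the groups $Z_Y$ are smooth if and only if $p$ is
  pretty good.
\end{theoremalpha}

The implication (i)$\Rightarrow$(ii) is a consequence of Herpel's theorem;
what we add is the converse. In place of a Springer isomorphism, the proof
of Theorem \ref{thm:group} uses the following result. Its terms are
explained in \S\ref{sub:canonical}.

\begin{theoremalpha}
  \label{thm:split}
  Let $G$ be semisimple and simply connected over an algebraically closed
  field $k$ of characteristic $p>0$. Let $u \in G(k)$ be unipotent, and let
  $H \subset C_G(u)$ be a closed subgroup scheme with $H(k) = C_G(u)(k)$.
  \begin{itemize}
  \item[(a)] $G/H$ has a canonical Frobenius splitting.
  \item[(b)] The $G$-module $k[G/H]$ has a good filtration.
  \item[(c)] The normalization of the closure of the conjugacy class of
    $u$ is Frobenius split.
  \end{itemize}
\end{theoremalpha}

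Special cases of Theorem \ref{thm:split} were known. For type $A$, see
Donkin \cite{Donkin} and Mehta and van der Kallen \cite{MvdK}. For regular
classes, see Thomsen \cite{Thomsen}, and for nilpotent orbits of height
two, see Bender and Perrin \cite{BP}. Kumar, Lauritzen and Thomsen
\cite{KLT} split the varieties $G \times^P R_uP$, for $P$ parabolic, by
matrix coefficients of the Steinberg module.

We use the same matrix coefficients as \cite{KLT}. The difficulty is to
show that they define a non-zero multiple of a splitting on an arbitrary
class. We deduce this from a count of points in the big cell, together with
Artin's vanishing theorem for the intersection complex of the closure of
the class. Point counts were used to produce splittings of affine space by
Knutson \cite{Knutson}.

Here is the plan. Sections \ref{sec:schemes} and \ref{sec:reductive}
collect facts on group schemes and on reductive groups. In
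\S\ref{sec:cell} we prove a non-vanishing theorem for the cohomology of the
intersection of a unipotent class with the big cell, and in
\S\ref{sec:split} we deduce Theorem \ref{thm:split}. Theorems
\ref{thm:group} and \ref{thm:lie} are proved in \S\ref{sec:center}.

\section{Recollections: group schemes and torsors}
\label{sec:schemes}

Smoothness may be checked over an algebraic closure, and it is automatic for
group schemes in characteristic zero. So from now on we work over an
algebraically closed field $k$ of characteristic $p>0$. Group schemes are
affine and of finite type, and subgroup schemes are closed.

\subsection{Fixed points}

If $H$ acts on $A$ by group automorphisms, then $\Lie(A^H) = \Lie(A)^H$
\cite[II.4.2.5]{DG}. Applying \cite[II.5.2.8]{DG} to the action of a
quotient of $H$ gives:

\begin{stmt}
  \label{stmt:fixed}
  Let $H_0 \subset H$ be normal, with $H/H_0$ either diagonalizable or
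  finite \'etale of order prime to $p$. If $A^{H_0}$ is smooth, then $A^H$
  is smooth.
\end{stmt}

A commutative group scheme is uniquely a product $D \times V$ with $D$
diagonalizable and $V$ unipotent \cite[IV.3.1.1]{DG}. The nilpotent
elements of its Lie algebra are those of $\Lie(V)$.

For $y \in A(k)$, we call a subgroup scheme $H \subset C_A(y)$ \emph{full}
if it has the same $k$-points as $C_A(y)$. Since $y \in C_A(y)$ and
$Y \in \Lie C_A(Y)$ for $Y \in \Lie(A)$, we have:

\begin{stmt}
  \label{stmt:double}
  $Z(C_A(y)) = C_A(C_A(y))$ and $Z(C_A(Y)) = C_A(C_A(Y))$. Moreover,
  $Y \in \Lie Z(C_A(Y))$.
\end{stmt}

\subsection{Equivariant torsors}
\label{sub:torsors}

Let $A$ be smooth and connected, let $H \subset A$ be a subgroup scheme, and
let $V$ be a finite dimensional $A$-module. A class $\xi \in H^1(H,V)$ is
represented by an extension of $H$-modules
\[
  0 \to V \to \widehat{E} \to k \to 0,
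\]
or equivalently by the fiber $E$ over $1 \in k$, which is an $H$-equivariant
torsor under $V$. We have $\xi = 0$ if and only if $E$ has an $H$-fixed
$k$-point.

The bundle $A \times^H E \to A/H$ is a torsor under
$A \times^H V \simeq (A/H) \times V$. Its class defines a linear map
\[
  \kappa : H^1(H,V) \to H^1(A/H,\OO) \tensor V,
\]
which is natural in $V$ and in the pair $(A,H)$.

\begin{stmt}
  \label{stmt:kappa}
  If $H^1(A, k[A/H] \tensor V) = 0$, then $\kappa$ is injective.
\end{stmt}

\begin{proof}
  The extension $\widehat{E}$ gives an exact sequence of vector bundles on
  $A/H$, and $\kappa(\xi)$ is the image of $1 \in k[A/H]$ under the
  connecting map. Suppose that $\kappa(\xi)=0$. The inverse image of the
  constants under $\ind_H^A \widehat{E} \to k[A/H]$ is then an extension of
  $k$ by $\ind_H^A V = k[A/H] \tensor V$. By hypothesis this extension of
  $A$-modules splits. Frobenius reciprocity now gives an $H$-fixed vector of
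  $\widehat{E}$ lying over $1$.
\end{proof}

\subsection{Frobenius splittings}

Write $F$ for the absolute Frobenius morphism of a variety $\YY$. A
\emph{Frobenius splitting} is an $\OO_\YY$-linear map
$\phi: F_*\OO_\YY \to \OO_\YY$ with $\phi(1)=1$.

If $\YY$ is smooth, with canonical sheaf $\omega$, let
$\Tr : F_*\omega \to \omega$ denote the Cartier operator on forms of top
degree. It is the trace map of $F$ in duality theory; see
\cite[\S1.3]{BK}. It commutes with automorphisms of $\YY$ and satisfies
$\Tr(f^p\eta) = f\Tr(\eta)$.

\begin{stmt}
  \label{stmt:radicial}
  Let $\pi : \YY \to \YY'$ be a finite, surjective, purely inseparable
  morphism of smooth varieties. If $\YY'$ is Frobenius split, then
  $\pi^* : H^1(\YY',\OO) \to H^1(\YY,\OO)$ is injective.
\end{stmt}

\begin{proof}
  For large $r$, the $p^r$-th power of a local function on $\YY$ is a
  rational function on $\YY'$, and it is regular because $\YY'$ is normal.
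  Thus the split injection $\OO_{\YY'} \to F^r_*\OO_{\YY'}$ factors through
  $\pi_*\OO_\YY$. So $\OO_{\YY'}$ is a direct summand of $\pi_*\OO_\YY$.
\end{proof}

\section{Recollections: reductive groups}
\label{sec:reductive}

Let $G$ be connected and reductive over $k$, and let $\Gt$ be the simply
connected cover of $G'$. The group $\Gt$ acts on $G$ by conjugation. Fix
opposite Borel subgroups $B = TU$ and $B^- = TU^-$, and write
$\Omega = B^-B$ for the big cell. Let $\Phi$ be the root system, with the
roots of $U$ positive. Let $N = \dim U$, and let $\rho$ be half the sum of
the positive roots.

There are finitely many unipotent classes \cite{Lusztig}. If $u$ lies in a
unipotent class of dimension $n$, the variety of Borel subgroups containing
$u$ has dimension $N - n/2$; see \cite{Spaltenstein} and
\cite[6.10]{Humphreys}. In particular $n$ is even. These facts hold in all
characteristics.

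\subsection{Smooth centers}
\label{sub:embedding}

The center $\zeta_G$ is diagonalizable, with character group
$X^*(T)/\Z\Phi$. It is smooth exactly when this group has no $p$-torsion.

The following standard construction reduces our questions to that case.
Embed $\zeta_G$ in a torus $S$, and let $G^+ = (G \times S)/\zeta_G$, with
$\zeta_G$ embedded antidiagonally. Then $G^+ = GS$ is reductive, with center
$S$ and derived group $G'$. We have $C_{G^+}(y) = C_G(y)S$ for $y \in G(k)$
and $C_{G^+}(Y) = C_G(Y)S$ for $Y \in \glie$. For every subgroup scheme
$H \subset G$,
\[
  C_{G^+}(HS)/S \simeq C_G(H)/\zeta_G.
\]

\subsection{Semisimple elements}

Let $s \in T(k)$ and $M = C_G(s)$. Then $M$ is smooth, and $M^o$ is
reductive with root system $\Psi = \{\alpha \in \Phi \mid \alpha(s)=1\}$.
Every unipotent element of $M$ lies in $M^o$, so $M/M^o$ has order prime to
$p$. For all this, see \cite[\S II.4]{SS}. We include a proof of the next
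well-known fact, since we need it for bad $p$.

\begin{stmt}
  \label{stmt:semisimple}
  If $\zeta_G$ is smooth, then the center of $M^o$ is smooth.
\end{stmt}

\begin{proof}
  It suffices to show that $\Z\Phi/\Z\Psi$ has no $p$-torsion. A base of
  $\Phi \cap \Q\Psi$ extends to a base of $\Phi$
  \cite[VI.1.7, Prop. 24]{Bourbaki}. We may therefore replace $\Phi$ by this
  subsystem, and then by one of its irreducible components.

  Now $\Psi$ has full rank. So evaluation at $s$ is a homomorphism
  $\chi: \Z\Phi \to k^\times$ whose image is finite, hence cyclic of order
  prime to $p$. Embed this image in $\R/\Z$, and lift $\chi$ to a point
  $x \in \Hom(\Z\Phi,\R)$. The roots which are integral at $x$ have full
  rank, so $x$ is a vertex of an alcove.

  After changing the lift and the base, there are two cases. If $x = 0$,
  then $\Psi = \Phi$. Otherwise $x = \varpi_\alpha^\vee/m$, where
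  $\varpi_\alpha^\vee$ is the fundamental coweight of a simple root $\alpha$
  and $m$ is the coefficient of $\alpha$ in the highest root. Then $\Psi$
  contains the highest root and the simple roots other than $\alpha$, and
  these span $\ker\chi$. In both cases $\Z\Phi/\Z\Psi$ is isomorphic to the
  image of $\chi$.
\end{proof}

\subsection{Good filtrations and canonical splittings}
\label{sub:canonical}

Suppose in this subsection that $G = \Gt$. For a dominant weight $\lambda$,
let $\nabla(\lambda) = \ind_{B^-}^G \lambda$. A \emph{good filtration} of a
$G$-module is an exhaustive ascending filtration whose successive quotients
are of this form. If $M$ and $V$ have good filtrations and $V$ is finite
dimensional, then $H^1(G, M \tensor V) = 0$ \cite[II.4.13]{Jantzen}.

Let $\YY$ be a $G$-variety. The space $\Hom(F_*\OO_\YY,\OO_\YY)$ is a
$G$-module, on which a scalar $z$ acts by $\phi \mapsto \phi(z\,\cdot)$. A
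splitting $\phi$ is \emph{canonical} if it is fixed by $T$ and if, for each
simple root subgroup $x_\alpha$, the translate $x_\alpha(z)\phi$ is a
polynomial in $z$ of degree at most $p-1$ \cite[4.1.1]{BK}. We use the
following theorem of Mathieu \cite{Mathieu}; see \cite[4.2.13]{BK}.

\begin{stmt}
  \label{stmt:mathieu}
  If $\YY$ has a canonical splitting, then $k[\YY]$ has a good filtration.
\end{stmt}

For $q = p^r$, let $\St_r = \nabla((q-1)\rho)$ be the Steinberg module, with
highest weight vector $v_r$. It is simple as a module for the $r$-th
Frobenius kernel $G_r$, and the fixed points of $U_r$ in it form the line
$kv_r$ \cite[II.3.10, II.3.18]{Jantzen}. Let $v_r^* \in \St_r^*$ be the
lowest weight vector with $v_r^*(v_r)=1$.

Let $\delta \in k[G]$ be the function with $\delta(u^-tu) = \rho(t)$ for
$u^- \in U^-$, $t \in T$ and $u \in U$. Its non-vanishing locus is $\Omega$.
Comparing values on $\Omega$, we see that
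\[
  \delta(g)^{q-1} = v_r^*(gv_r) \qquad (g \in G).
\]

\subsection{The adjoint representation}

The Lie algebra of an adjoint group need not have a good filtration. The
following substitute will suffice.

\begin{stmt}
  \label{stmt:adjoint}
  Suppose that $\zeta_G$ is smooth. There are a simply connected semisimple
  group $\Gt^\sharp$ with adjoint quotient $G^\sharp$, an isogeny
  $\tau : \Gt \to \Gt^\sharp$ which is bijective on $k$-points, and a
  homomorphism $\psi : G \to G^\sharp$ compatible with $\tau$, such that
  \begin{itemize}
  \item[(a)] $\nlie = \ker d\psi$ has a good filtration as a $\Gt$-module,
    and
  \item[(b)] $\qlie = d\psi(\glie)$ has a good filtration as a
    $\Gt^\sharp$-module.
  \end{itemize}
\end{stmt}

\begin{proof}
  The map $G \to G/\zeta_G$ is smooth, and the kernel of its differential is
  a trivial module. We may therefore suppose that $G$ is adjoint and, taking
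  products, that it is simple.

  We make two observations. First, suppose that a module $M$ has the
  character of $\nabla(\lambda)$ and that $M^U$ is its $\lambda$-weight
  line. Then $M \simeq \nabla(\lambda)$. Indeed, the $B^-$-linear projection
  $M \to \lambda$ induces a map $M \to \nabla(\lambda)$, which is injective
  because it is injective on $M^U$. Second, $\glie^U$ has no non-zero vector
  of weight $0$, because the differentials of the simple roots form a basis
  of $\Lie(T)^*$.

  Let $\theta$ and $\theta_s$ be the highest root and the highest short
  root; they are the only dominant roots. Let $m \in \{1,2,3\}$ be the ratio
  of their squared lengths.

  Suppose that $p \ne m$. If $m>1$, then $\theta - \theta_s$ is a positive
  root, and for a Chevalley basis
  $[X_{\theta-\theta_s},X_{\theta_s}] = \pm mX_\theta \neq 0$. So for any
  $m$ we have $\glie^U = kX_\theta$, whence $\glie \simeq \nabla(\theta)$.
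  We take $\tau$ and $\psi$ to be the identity.

  Suppose that $p=m$. Let $\tau$ be the special isogeny
  \cite[\S7.1]{CGP}. It maps long root subgroups isomorphically onto short
  root subgroups, and it maps short root subgroups onto long ones by
  Frobenius. On characters it sends each simple root $\alpha^\sharp$ to
  $\alpha$ if $\alpha$ is long, and to $p\alpha$ if $\alpha$ is short. Thus
  it induces an isogeny $\psi$ of the adjoint groups.

  The weights of $\nlie$ are the short roots, each once, and $0$, with
  multiplicity the number of short simple roots. This is the character of
  $\nabla(\theta_s)$, so the two observations give
  $\nlie \simeq \nabla(\theta_s)$. The weights of the submodule
  $\qlie \subset \Lie(G^\sharp)$ have the same description in terms of the
  roots of $G^\sharp$. Hence $\qlie \simeq \nabla(\theta_s^\sharp)$.
\end{proof}

\section{Unipotent classes and the big cell}
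\label{sec:cell}

In this section $k$ is an algebraic closure of $\F_p$, and $G$ is semisimple
and simply connected. Give $G$ a split $\F_p$-structure for which $T$ is
split and $B$ is defined over $\F_p$. Let $\KK$ be a unipotent class of
dimension $n$, and let $q$ be a power of $p$ such that $\KK$ has a point over
$\F_q$.

Cohomology means \'etale cohomology over $k$, Frobenius means the geometric
Frobenius of $\F_q$, and $\ell$ is a prime different from $p$. Our aim is to
show that $H^n_c(\KK \cap \Omega,\Z/p)$ is non-zero.

\subsection{A congruence}

\begin{stmt}
  \label{stmt:congruence}
  Let $Q$ be a power of $p$, and let $\mathbf{c} \neq \{1\}$ be a conjugacy
  class of unipotent elements of the finite group $G(\F_Q)$. Then $Q$ divides
  the cardinality of $\mathbf{c} \cap \Omega$.
\end{stmt}

\begin{proof}
  Consider complex functions on the set of $\F_Q$-rational Borel subgroups. A
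  \emph{panel} is the set of those contained in a given rational parabolic
  subgroup of semisimple rank one. The functions whose sum over every panel
  is zero form the Steinberg representation of $G(\F_Q)$. It is irreducible,
  and its character vanishes on elements which are not semisimple
  \cite[Ch. 6]{Carter}. So the sum of the elements of $\mathbf{c}^{-1}$ acts
  on it as zero.

  Let $l(B')$ be the length of the relative position of $B^-$ and $B'$, and
  put $f(B') = (-Q)^{N - l(B')}$. In each panel, $l$ takes some value $a$ once
  and the value $a+1$ exactly $Q$ times. Thus $f$ lies in the Steinberg
  representation, and
  \[
    \sum_{g \in \mathbf{c}} f(gBg^{-1}) = 0.
  \]
  The term indexed by $g$ is $1$ if $g \in \Omega$, and otherwise it is
  divisible by $Q$.
\end{proof}

\subsection{The intersection complex}

Let $\PP$ be the intersection complex of the closure $\overline{\KK}$, taken
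over $\F_q$. We normalize it to be $\Ql$ in degree $0$ on $\KK$, so that
$\PP[n]$ is perverse. For $b>0$, the support of $\HH^b\PP$ has dimension less
than $n-b$.

A constructible sheaf is called \emph{integral} if the Frobenius eigenvalues
on its stalks at closed points are algebraic integers. We need Deligne's
integrality theorem \cite[XXI, 5.2.2]{SGA7}:

\begin{stmt}
  \label{stmt:deligne}
  Let $\mathcal{F}$ be an integral sheaf on a separated scheme $S$ of finite
  type over $\F_q$, and let $\alpha$ be an eigenvalue of Frobenius on
  $H^a_c(S,\mathcal{F})$. Then $\alpha$ is an algebraic integer. If
  $a > \dim S$, then so is $\alpha/q$; in particular $\alpha \neq 1$.
\end{stmt}

The following facts are standard. Part (b) comes from Springer theory as in
\cite{BM}; we indicate why no hypothesis on $p$ is needed.

\begin{stmt}
  \label{stmt:stalks}
  \begin{itemize}
  \item[(a)] The sheaves $\HH^i\PP$ are integral.
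  \item[(b)] The stalk $(\HH^i\PP)_1$ at the identity is non-zero for $i=0$
    and is zero for odd $i$. For even $i$, all its Frobenius eigenvalues
    equal $q^{i/2}$.
  \end{itemize}
\end{stmt}

\begin{proof}
  Let $f : V \to G$ be a proper morphism over $\F_q$, with $V$ smooth of pure
  dimension $n+2d$. The perverse sheaf ${}^p\HH^0(Rf_*\Ql[n+2d])$ is pure, so
  it decomposes canonically according to supports \cite[5.3.11]{BBD}. Suppose
  that $\PP(-d)[n]$ is a direct summand of it. The perverse filtration of
  $Rf_*\Ql$ splits over $k$ \cite[5.4.5]{BBD}. It follows that, for each
  closed point $x$,
  \[
    (*) \qquad (\HH^i\PP)_x(-d) \ \text{is a Frobenius subquotient of}\
    H^{i+2d}(f^{-1}(x),\Ql).
  \]

  For (a), let $f : V \to \overline{\KK}$ be a generically \'etale alteration
  with $V$ smooth \cite{deJong}, and take $d=0$. Over a dense open set, $\Ql$
  is a direct summand of $f_*\Ql$. So $(*)$ holds, and (a) follows from
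  \ref{stmt:deligne}.

  For (b), let $f : G \times^B U \to G$ be the Springer map, and take
  $d = N - n/2$. By the dimension formula recalled in \S\ref{sec:reductive},
  $f$ is semismall and its fibers over $\KK$ have dimension $d$. The summand
  of $Rf_*\Ql[2N]$ with strict support $\overline{\KK}$ is therefore the
  intermediate extension of $(R^{2d}f_*\Ql)_{\mid\KK}[n]$. This local system
  is the twist by $(-d)$ of the permutation sheaf on the $d$-dimensional
  components of the fibers. It has $\Ql(-d)$ as a direct summand, so again
  $(*)$ holds.

  Now $f^{-1}(1) = G/B$ has no odd cohomology, and Frobenius acts on its
  $H^{2j}$ as $q^j$. This gives the assertions on odd degrees and on
  eigenvalues. Finally, $1 \in \overline{\KK}$, and $\HH^0\PP$ contains the
  constant sheaf on $\overline{\KK}$.
\end{proof}

\subsection{The eigenvalue one}

\begin{stmt}
  \label{stmt:eigenvalue}
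  The number $1$ is an eigenvalue of Frobenius on
  $H^n_c(\KK \cap \Omega,\Q_\ell)$.
\end{stmt}

\begin{proof}
  Put $\XX = \overline{\KK} \cap \Omega$, $\XX_0 = \KK \cap \Omega$ and
  $D = \XX \smallsetminus \XX_0$. Let $t_r$ be the trace function of $\PP$ on
  $G(\F_{q^r})$, extended by zero outside $\overline{\KK}$. It is a class
  function supported on unipotent elements. By \ref{stmt:stalks}, its values
  are algebraic integers, and $t_r(1) \equiv e \pmod{q^r}$, where
  $e = \dim (\HH^0\PP)_1 > 0$.

  Let $m(\alpha)$ be the alternating sum of the multiplicities of $\alpha$ as
  a Frobenius eigenvalue on the groups $H^i_c(\XX,\PP)$. The trace formula and
  \ref{stmt:congruence} give congruences of algebraic integers
  \[
    \sum_\alpha m(\alpha)\alpha^r = \sum_{x \in \XX(\F_{q^r})} t_r(x)
    \equiv t_r(1) \equiv e \pmod{q^r}.
  \]
  So $s_r = \sum_\alpha m(\alpha)\alpha^r - e$ tends to $0$ for any $p$-adic
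  absolute value on $\overline{\Q}$. Choose a polynomial $\sum_j c_jt^j$ over
  $\overline{\Q}$ which has value $1$ at $1$ and vanishes at all the other
  eigenvalues. Then $\sum_j c_js_{r+j} = m(1) - e$ for every $r \geq 1$.
  Letting $r$ grow, we find $m(1) = e \neq 0$.

  Thus $1$ is an eigenvalue on $H^i_c(\XX,\PP)$ for some $i$. Since $\XX$ is
  affine and $\PP[n]$ is perverse, Artin's vanishing theorem
  \cite[\S4.1]{BBD} gives $i \geq n$.

  The group $H^i_c(D,\PP)$ is filtered by subquotients of the groups
  $H^a_c(D,\HH^b\PP)$ with $a+b=i$. For each $b \geq 0$, the support of
  $\HH^b\PP$ on $D$ has dimension less than $n-b$, and $n-b \leq a$. By
  \ref{stmt:deligne}, $1$ is not an eigenvalue on $H^i_c(D,\PP)$. The exact
  sequence
  \[
    H^i_c(\XX_0,\Ql) \to H^i_c(\XX,\PP) \to H^i_c(D,\PP)
  \]
  shows that it is an eigenvalue on $H^i_c(\XX_0,\Ql)$. Applying
  \ref{stmt:deligne} to $\XX_0$ gives $i \leq n$, so $i=n$.
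\end{proof}

\subsection{Passage to $p$-torsion coefficients}
\label{sub:p-torsion}

The next statement is a form of the familiar principle that cohomology of
weight zero is combinatorial.

\begin{stmt}
  \label{stmt:l-to-p}
  Let $S$ be a quasi-projective variety over $\F_q$. If $1$ is an eigenvalue
  of Frobenius on $H^i_c(S,\Q_\ell)$, then $H^i_c(S,\Z/p) \neq 0$.
\end{stmt}

\begin{proof}
  Let $P$ be a projective closure of $S$, with boundary $D$. By \cite{deJong}
  and the construction of \cite[\S6.2]{Hodge}, there are compatible proper
  hypercoverings $P_\bullet \to P$ and $D_\bullet \to D$ whose terms are
  smooth and projective over $\F_q$.

  Proper cohomological descent holds for all torsion coefficients, and the
  cohomology groups of projective varieties with finite coefficients are
  finite. Passing to the limit gives, for every prime $\lambda$ including
  $\lambda = p$, a Frobenius-equivariant spectral sequence
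  \[
    E_1^{a,b} = H^b(P_a,\Q_\lambda) \oplus H^b(D_{a-1},\Q_\lambda)
    \ \Longrightarrow\ H^{a+b}_c(S,\Q_\lambda).
  \]

  The eigenvalues on $E_1^{a,b}$ have complex absolute value $q^{b/2}$. For
  $\lambda \neq p$, this is \cite{Weil}. For $\lambda = p$, \'etale cohomology
  gives the slope zero part of crystalline cohomology
  \cite[II.5]{Illusie}, and one applies \cite{KM}. So the generalized
  $1$-eigenspace of $H^i_c(S,\Q_\lambda)$ is isomorphic to that of
  $E_2^{i,0}$.

  The row $b=0$ is obtained by extension of scalars from a complex of
  $\Q$-vector spaces with Frobenius action, namely the functions on the
  connected components. Hence the dimension of this eigenspace does not depend
  on $\lambda$, and $H^i_c(S,\Q_p) \neq 0$. If $H^i_c(S,\Z/p)$ were zero, then
  by induction every $H^i_c(S,\Z/p^m)$ would be zero, a contradiction.
\end{proof}

Combining \ref{stmt:eigenvalue} and \ref{stmt:l-to-p}, we obtain:

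\begin{theorem}
  $H^n_c(\KK \cap \Omega,\Z/p) \neq 0$.
\end{theorem}

This theorem remains true over any algebraically closed field of
characteristic $p$. Indeed, there are finitely many unipotent classes, so they
all arise by base change from $\overline{\F}_p$. By proper base change,
cohomology with compact supports is unchanged by this extension of the field.

\section{Frobenius splitting of unipotent classes}
\label{sec:split}

Let $k$ again be any algebraically closed field of characteristic $p$. Let
$G$, $u$ and $H$ be as in Theorem \ref{thm:split}, and let $\KK$ be the class
of $u$. Put $\YY = G/H$; it is smooth and quasi-projective, of dimension
$n = \dim \KK$. Define $\iota : \YY \to G$ by $\iota(gH) = gug^{-1}$.

We also write $\delta$ for $\delta \circ \iota$, and we let $\YY_\delta$ be its
non-vanishing locus. Since $C_G(u)/H$ is infinitesimal, the map
$\YY_\delta \to \KK \cap \Omega$ is a finite universal homeomorphism. Such a
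map does not change \'etale cohomology, so \S\ref{sub:p-torsion} gives
\[
  H^n_c(\YY_\delta,\Z/p) \neq 0.
\]

\subsection{A form fixed by the Cartier operator}

\begin{stmt}
  \label{stmt:fixed-form}
  There is a non-zero $\eta \in H^0(\YY_\delta,\omega)$ with $\Tr(\eta) = \eta$.
\end{stmt}

\begin{proof}
  Let $j : \YY_\delta \to P$ be an open immersion into a normal projective
  variety. Let $\II$ be the ideal sheaf of the reduced boundary. The
  Artin--Schreier sequence
  \[
    0 \to j_!\,\Z/p \to \II \xrightarrow{F-1} \II \to 0
  \]
  is exact in the \'etale topology. For a $p$-linear operator $F$ on a finite
  dimensional $k$-vector space, $F-1$ is surjective. Hence
  $H^n_c(\YY_\delta,\Z/p)$ is the group of fixed points of $F$ on $H^n(P,\II)$.
  In particular, $F$ is not nilpotent on $H^n(P,\II)$.

  By Serre duality, the dual of $H^n(P,\II)$ is $\Hom(\II,\omega_P)$, where
  $\omega_P$ is the dualizing sheaf. This sheaf is torsion-free, so restriction
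  embeds $\Hom(\II,\omega_P)$ in $H^0(\YY_\delta,\omega)$. Under this
  embedding, the transpose of $F$ is $\Tr$. Thus $\Tr$ is a non-nilpotent
  $p^{-1}$-linear operator on a finite dimensional subspace of
  $H^0(\YY_\delta,\omega)$. Since $k$ is algebraically closed, it has a
  non-zero fixed vector.
\end{proof}

\subsection{An invariant volume form}

Write $M = H^0(\YY,\omega)$; it is a rational $G$-module. The proof below uses
the contraction of weights by the functor
$\Hom_{G_r}(\St_r,\St_r \tensor -)$, which is studied in \cite{GK}.

\begin{stmt}
  \label{stmt:volume}
  The form $\nu = \delta\eta$ extends to a $G$-invariant, nowhere vanishing
  form on $\YY$, and $\Tr(\delta^{p-1}\nu) = \nu$.
\end{stmt}

\begin{proof}
  For each $q = p^r$, we have
  \[
    \nu = \delta\Tr^r(\eta) = \Tr^r(\delta^q\eta) = \Tr^r(\delta^{q-1}\nu).
  \]
  When $q$ is large, $\delta^q\eta$ lies in $M$. Hence $\nu \in M$. It remains
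  to prove that $\nu$ is invariant, since a non-zero invariant form on a
  homogeneous space vanishes nowhere.

  Let $E \subset M$ be a finite dimensional submodule containing $\nu$. Choose
  $q = p^r$ so large that no non-zero weight of $E$ lies in $qX^*(T)$. Let
  $M^{(r)}$ be the $r$-th Frobenius twist of $M$. It is the group $M$ with the
  same action of $G(k)$, but with $z \in k$ acting as $z^{1/q}$. The map
  $\Tr^r : M \to M^{(r)}$ is $k$-linear and $G$-equivariant, and $G_r$ acts
  trivially on $M^{(r)}$.

  For $\lambda \in \St_r^*$ and $v \in \St_r$, define
  $c_{\lambda,v} \in k[\YY]$ by $c_{\lambda,v}(x) = \lambda(\iota(x)v)$. Since
  $\iota$ is equivariant for conjugation,
  $g \cdot c_{\lambda,v} = c_{g\lambda,gv}$. We thus obtain a homomorphism of
  $G$-modules
  \[
    \St_r^* \tensor \St_r \tensor E \to M^{(r)}, \qquad
    \lambda \tensor v \tensor e \mapsto \Tr^r(c_{\lambda,v}\,e).
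  \]
  Let $L$ be its image. Since $\delta^{q-1} = c_{v_r^*,v_r}$, we have
  $\nu \in L$. Since $G_r$ acts trivially on $L$, there are injections
  \[
    L^* \hookrightarrow \Hom_{G_r}(\St_r,\St_r \tensor E^*)
    \hookrightarrow (\St_r \tensor E^*)^{U_r}.
  \]
  The second is evaluation at $v_r$. It is injective because $\St_r$ is a
  simple $G_r$-module, and it adds $(q-1)\rho$ to weights.

  Filter $E^*$ by $B$-submodules with one dimensional quotients. Taking fixed
  points is left exact, and $(\St_r)^{U_r} = kv_r$. So each weight of
  $(\St_r \tensor E^*)^{U_r}$ is the sum of $(q-1)\rho$ and a weight of $E^*$.
  Therefore each weight of $L$ is a weight of $E$.

  The weights of $L$ also lie in $qX^*(T)$, so they are all zero. Hence $G$
  acts trivially on $L$, and $\nu$ is invariant.
\end{proof}

\subsection{The splitting}

\begin{proof}[Proof of Theorem \ref{thm:split}]
  For $a \in k[\YY]$, define $\phi_a : F_*\OO_\YY \to \OO_\YY$ by
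  \[
    \phi_a(f) = \Tr(fa\nu)/\nu.
  \]
  Since $\nu$ is invariant, $a \mapsto \phi_a$ is a homomorphism of
  $G$-modules. Take $a = \delta^{p-1} = c_{v_1^*,v_1}$. By \ref{stmt:volume},
  $\phi_a(1) = 1$, so $\phi_a$ is a splitting.

  The function $a$ is fixed by $T$. For a simple root $\alpha$, we have
  $x_\alpha(z)a = c_{x_\alpha(z)v_1^*,v_1}$. This is a polynomial in $z$ of
  degree at most $p-1$, because $v_1^*$ is a lowest weight vector of weight
  $-(p-1)\rho$. So $\phi_a$ is canonical. This proves (a), and (b) follows from
  \ref{stmt:mathieu}.

  For (c), take $H = C_G(u)$, so that $\YY = \KK$. Unipotent classes have even
  dimension and are finite in number, so the complement of $\KK$ in its closure
  has codimension at least $2$. The normalization of the closure is therefore
  $\Spec k[\KK]$. The splitting of $\KK$ induces a splitting of the ring
  $k[\KK]$.
\end{proof}

\begin{rem}
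  When $p$ is good, the simply connected group $G$ has a Springer isomorphism
  \cite[Theorem 1.1]{Cotner22}. So in that case Theorem \ref{thm:split} holds
  for every nilpotent orbit as well.
\end{rem}

\section{Centers of centralizers}
\label{sec:center}

In this section $G$ is any connected reductive group over $k$.

\subsection{Unipotent elements of the simply connected cover}

The key case of Theorem \ref{thm:group} is the following.

\begin{stmt}
  \label{stmt:key}
  Suppose that $\zeta_G$ is smooth. Let $u \in \Gt(k)$ be unipotent, and let
  $H \subset C_{\Gt}(u)$ be full. Then the fixed point scheme $G^H$ is smooth.
\end{stmt}

\begin{proof}
  Let $R \to R_0$ be a surjection of local Artin $k$-algebras with residue
  field $k$, whose kernel is one dimensional. By the infinitesimal criterion
  for smoothness, it suffices to lift each $z \in G^H(R_0)$ to $G^H(R)$.

  Let $\Gamma$ and $\Gamma_0$ be the Weil restrictions to $k$ of $G_{/R}$ and
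  $G_{/R_0}$. They are smooth affine groups. A basis of the kernel of
  $R \to R_0$ gives a $\Gt$-equivariant exact sequence
  \[
    1 \to \glie \to \Gamma \to \Gamma_0 \to 1.
  \]
  Moreover $G^H(R) = \Gamma^H(k)$ and $G^H(R_0) = \Gamma_0^H(k)$. The fiber $E$
  of $\Gamma$ over $z$ is an $H$-equivariant torsor under $\glie$. Let
  $\xi \in H^1(H,\glie)$ be its class. We must show that $\xi=0$.

  \emph{Step 1: $\kappa(\xi)=0$.} Since $z$ is fixed by $H$, its orbit map
  factors through a morphism $\Gt/H \to \Gamma_0$. The pull-back along this
  morphism of the $\glie$-torsor $\Gamma \to \Gamma_0$ is $\Gt \times^H E$. As
  $\Gamma_0$ is affine, the torsor $\Gamma \to \Gamma_0$ is trivial. So its
  pull-back is trivial too.

  Now take $\tau$, $\psi$, $\nlie$ and $\qlie$ as in \ref{stmt:adjoint}, and
  let $H^\sharp = \tau(H)$. Since $\tau$ is bijective on $k$-points, $H^\sharp$
  is a full subgroup scheme of $C_{\Gt^\sharp}(\tau(u))$. Thus Theorem
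  \ref{thm:split} applies to both $\Gt/H$ and $\Gt^\sharp/H^\sharp$. By
  \ref{stmt:adjoint} and \ref{stmt:kappa}, the maps
  \begin{align*}
    \kappa &: H^1(H,\nlie) \to H^1(\Gt/H,\OO) \tensor \nlie, \\
    \kappa^\sharp &: H^1(H^\sharp,\qlie) \to
      H^1(\Gt^\sharp/H^\sharp,\OO) \tensor \qlie
  \end{align*}
  are injective.

  \emph{Step 2: the image $\overline{\xi}$ of $\xi$ in $H^1(H,\qlie)$ is zero.}
  The class $\overline{\xi}$ is represented by $E/\nlie$. The map $\psi$ embeds
  $E/\nlie$ equivariantly in the Weil restriction of $G^\sharp_{/R}$, on which
  $\Gt$ acts through $\tau$. So $H \cap \ker\tau$ acts trivially on $E/\nlie$,
  and $\overline{\xi}$ is the inflation of a class
  $\xi^\sharp \in H^1(H^\sharp,\qlie)$.

  The map $\pi : \Gt/H \to \Gt^\sharp/H^\sharp$ is finite, surjective and
  purely inseparable. By naturality and Step 1,
  \[
    \pi^*\kappa^\sharp(\xi^\sharp) = \kappa(\overline{\xi}) = 0.
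  \]
  Since $\Gt^\sharp/H^\sharp$ is Frobenius split, \ref{stmt:radicial} gives
  $\kappa^\sharp(\xi^\sharp)=0$. Hence $\xi^\sharp = 0$ and
  $\overline{\xi} = 0$.

  \emph{Step 3: $\xi=0$.} By Step 2, $\xi$ is the image of a class
  $\xi' \in H^1(H,\nlie)$. The injective map
  \[
    H^1(\Gt/H,\OO) \tensor \nlie \to H^1(\Gt/H,\OO) \tensor \glie
  \]
  takes $\kappa(\xi')$ to $\kappa(\xi)=0$. So $\kappa(\xi')=0$. Hence $\xi'=0$
  and $\xi=0$.
\end{proof}

\subsection{Arbitrary group elements}

The commutator map in the next proof is the one studied in \cite{Cotner26}.

\begin{stmt}
  \label{stmt:unipotent}
  Suppose that $\zeta_G$ is smooth. If $u \in G(k)$ is unipotent and
  $H \subset C_G(u)$ is full, then $C_G(H)$ is smooth.
\end{stmt}

\begin{proof}
  Let $\widetilde{u} \in \Gt(k)$ be the unipotent element lying over $u$. Let
  $\widetilde{H} \subset \Gt$ be the inverse image of the image of $H$ in
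  $G/\zeta_G$. Then $H$ and $\widetilde{H}$ have the same image in $G/\zeta_G$,
  so $C_G(H) = G^{\widetilde{H}}$.

  For a point $h$ of $\widetilde{H}$ with values in any $k$-algebra, the
  commutator $[h,\widetilde{u}]$ is central in $\Gt$. So
  $h \mapsto [h,\widetilde{u}]$ is a homomorphism
  $\widetilde{H} \to \zeta_{\Gt}$, with kernel
  $H_0 = \widetilde{H} \cap C_{\Gt}(\widetilde{u})$. In particular,
  $\widetilde{H}/H_0$ is diagonalizable.

  Each $k$-point of $C_{\Gt}(\widetilde{u})$ maps into $C_G(u)(k) = H(k)$, so
  $H_0$ is full in $C_{\Gt}(\widetilde{u})$. Thus $G^{H_0}$ is smooth by
  \ref{stmt:key}, and $G^{\widetilde{H}}$ is smooth by \ref{stmt:fixed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
  We may take $K=k$. We first prove (b). By \S\ref{sub:embedding}, we may
  suppose that $\zeta_G$ is smooth, and it suffices to show that $C_G(H)$ is
  smooth.

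  Let $y=su$ be the Jordan decomposition, and put $M = C_G(s)$. The closed
  subgroup generated by $y$ contains $s$ and $u$, so $C_G(y) = C_M(u)$ as group
  schemes. Since $s \in H(k)$, we have $C_G(H) \subset M$. Hence $(M^o)^H$ is
  an open subgroup scheme of $C_G(H)$, and it is enough to prove it smooth.

  The reductive group $M^o$ contains $u$, and it has smooth center by
  \ref{stmt:semisimple}. The subgroup scheme $H_1 = H \cap M^o$ is full in
  $C_{M^o}(u)$. So $(M^o)^{H_1}$ is smooth by \ref{stmt:unipotent}. Since
  $H/H_1$ is a subgroup of $M/M^o$, it is \'etale of order prime to $p$. By
  \ref{stmt:fixed}, $(M^o)^H$ is smooth. This proves (b).

  By \ref{stmt:double}, (a) is the case $H = C_G(y)$ of (b). The first assertion
  of (c) follows, since an extension of smooth group schemes is smooth.

  Finally, let $y$ be unipotent, and write $Z_y = D \times V$ with $D$
  diagonalizable and $V$ unipotent. Then $\zeta_G \subset D$. Write
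  $\glie = \glie^D \oplus \mathfrak{m}$, where $\mathfrak{m}$ is the sum of the
  non-zero weight spaces of $D$. The unipotent operator $\Ad(y)$ preserves
  $\mathfrak{m}$. It has no non-zero fixed vector there, because
  $\glie^y = \Lie C_G(y) \subset \glie^D$. So $\mathfrak{m}=0$ and
  $D \subset \ker\Ad = \zeta_G$. Thus $Z_y = \zeta_G \times V$, and the
  smoothness of $Z_y$ implies that of $\zeta_G$.
\end{proof}

\begin{stmt}
  \label{stmt:reduced}
  Suppose that $\zeta_G$ is smooth. Let $y \in G(k)$ and $C = C_G(y)_\red$. Then
  $Z(C)$ is smooth, and $\Lie Z(C) = \glie^C$.
\end{stmt}

\begin{proof}
  By Theorem \ref{thm:group}(b), $C_G(C)$ is smooth. It lies in $C_G(y)$ because
  $y \in C$, and being reduced it lies in $C$. So $Z(C) = C_G(C)$.
\end{proof}

\subsection{Elements of the Lie algebra}

We need a theorem of Springer: if $p$ is bad for $G$, then a regular unipotent
element does not lie in the identity component of its centralizer
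\cite{Springer}, \cite[III.1.14]{SS}. Write $X = \sum_\alpha X_\alpha$, the sum
being over the simple roots.

\begin{proof}[Proof of Theorem \ref{thm:lie}]
  (i)$\Rightarrow$(ii). Under (i), $p$ is pretty good for the group $G^+$ of
  \S\ref{sub:embedding}. By Herpel's theorem \cite[Theorem 1.1]{Herpel},
  $C_{G^+}(C_G(Y)S)$ is smooth. Its quotient by $S$ is $Z_Y/\zeta_G$, by
  \ref{stmt:double}.

  (ii)$\Rightarrow$(iii) is clear.

  (iii)$\Rightarrow$(iv). The unipotent factor of $Z_X$ is a quotient of
  $Z_X/\zeta_G$, so it is smooth. By \ref{stmt:double}, its Lie algebra contains
  the nilpotent element $X$.

  (iv)$\Rightarrow$(i). Let $V$ be the unipotent factor of $(Z_X)_\red^o$. It is
  smooth, connected and commutative, and $X \in \Lie(V)$.

  We claim that $V \subset U$. By the Bruhat decomposition, $V$ lies in
  $bwUw^{-1}b^{-1}$ for some $b \in B(k)$ and some $w$ in the Weyl group. Then
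  $\Ad(b^{-1})X$ lies in $\Lie(U \cap wUw^{-1})$. It has a non-zero component
  along every simple root, so $w=1$, as claimed.

  For each simple root $\alpha$, the corresponding coordinate on $U$ does not
  vanish identically on $V$, since its differential is non-zero on $X$. As $V$
  is irreducible, some $u \in V(k)$ has all these coordinates non-zero. So $u$
  is regular unipotent, and $u \in V \subset C_G(u)^o$. By Springer's theorem,
  $p$ is good.

  Suppose now that $p$ divides the order of $\pi_1(G')$. Then the kernel
  $\mathfrak{k}$ of $\Lie(\Gt) \to \glie$ is non-zero, and it consists of
  central semisimple elements. We identify the root subgroups and root spaces of
  $\Gt$ with those of $G$. In $\Lie(\Gt)$, choose root vectors $X_{-\alpha}$ so
  that the elements $h_\alpha = [X_\alpha,X_{-\alpha}]$ are the differentials of
  the simple coroots. These form a basis for the Lie algebra of the maximal
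  torus of $\Gt$.

  Take $0 \neq h = \sum_\alpha c_\alpha h_\alpha \in \mathfrak{k}$, and put
  $X' = \sum_\alpha c_\alpha X_{-\alpha}$. Then $X'$ is nilpotent, and
  $[X,X'] = h$ in $\Lie(\Gt)$. So the image of $X'$ in $\glie$ lies in
  $\Lie C_G(X)$, and this image is fixed by $V$.

  For $v \in V(k)$, we therefore have $\Ad(v)X' = X' + h_v$ with
  $h_v \in \mathfrak{k}$. This is a Jordan decomposition of the nilpotent
  element $\Ad(v)X'$, so $h_v=0$. Since $V$ is reduced, it fixes $X'$ in
  $\Lie(\Gt)$. Differentiating gives $h = [X,X'] = 0$, a contradiction. This
  proves (i).

  The last assertion of the theorem follows, because $Z_Y = \zeta_G$ when $Y=0$.
\end{proof}

\end{document}
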